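\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\DD}{\widehat{\mathcal{D}}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\om}{\omega}
\newcommand{\z}{\zeta}
\newcommand{\vp}{\varphi}
\newcommand{\wt}{\widetilde}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}
\newtheorem{theo}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{coro}[lem]{Corollary}
\newtheorem{lettertheorem}{Theorem}
\renewcommand{\thelettertheorem}{\Alph{lettertheorem}}

\newenvironment{proofof}[1]
{\noindent{\it Proof of #1. }}{\hfill $\Box$\par\vspace{2.5mm}}

\numberwithin{equation}{section}

\begin{document}

\title[Zero divisors, factorization and invariant subspaces]{Zero divisors, factorization and invariant subspaces of index one in weighted Bergman spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


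\maketitle

\begin{abstract}
Every invariant subspace of index one in the Bergman space $A^p_\om$, where $0<p<\infty$ and $\om$ is a radial doubling weight, is shown to be generated by a single function. The generator can be chosen to divide the subspace boundedly and to multiply $H^p$ into $A^p_\om$, with constants depending on the weight only. This gives bounded zero divisors of unit norm and an inner-outer type factorization for all such weights, including the standard weights for which the theory of contractive divisors fails. For the unweighted space $A^p$ with $1<p<\infty$ it follows that each invariant subspace of index one is generated by its extremal function. The proofs apply Luecking's regularization of zeros to the Riesz measure of a solution of a curvature equation.
\end{abstract}

\section{Introduction and main results}

We write $\Hcal(\D)$ for the analytic functions on the unit disc $\D$, and $dA$ and $dm$ for the normalized Lebesgue measures on $\D$ and on the circle $\T$. Given $0<p<\infty$ and a nonnegative integrable radial function $\om$, the Bergman space $A^p_\om$ is formed by those $f\in\Hcal(\D)$ for which
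$$
\|f\|_{A^p_\om}^p=\int_\D|f(z)|^p\om(z)\,dA(z)<\infty.
$$
The choice $\om(z)=(1-|z|^2)^\alpha$, $\alpha>-1$, gives the standard space $A^p_\alpha$, and $A^p=A^p_0$. The Hardy spaces are denoted by $H^p$. We assume that $\widehat\om(r)=\int_r^1\om(s)\,ds$ is positive and that $\widehat\om(r)\le C\widehat\om(\frac{1+r}2)$ for some $C$ and all $0\le r<1$. The class of these doubling weights is denoted by $\DD$. It contains all standard weights.

A closed subspace $M\ne\{0\}$ of $A^p_\om$ is \emph{invariant} if $zM\subset M$, and its \emph{index} is the dimension of $M/zM$. The smallest invariant subspace containing $f$ is denoted by $[f]$, and $f$ is \emph{cyclic} if $[f]=A^p_\om$. In $H^p$ a Blaschke product removes the zeros of a function without changing its norm, and every invariant subspace is generated by an inner function. This paper is about the Bergman space counterparts of these two facts.

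We first discuss division. Horowitz~\cite{Hor} and Luecking~\cite{L} found canonical products by which the zeros of a Bergman function can be divided out boundedly, and Korhonen and R\"atty\"a~\cite{KR} extended Luecking's theorem to all $\om\in\DD$. These products need not belong to the space, however. Hedenmalm~\cite{H} discovered that each zero sequence of $A^2$ has a divisor of unit norm which acts contractively, and Duren, Khavinson, Shapiro and Sundberg~\cite{DKSS1,DKSS2} proved the same for every $A^p$. The divisor is the \emph{extremal function} of the subspace $M$ determined by the zeros. This is the function maximizing $\operatorname{Re}f^{(n)}(0)$ over the unit ball of $M$, where $n$ is the order of the common zero at the origin. The theory was extended to $A^2_\alpha$ with $-1<\alpha\le1$, see~\cite{Sh1}, and to logarithmically subharmonic reproducing weights~\cite{HJS}. Hedenmalm and Zhu~\cite{HZ} showed that it breaks down in $A^2_\alpha$ for $\alpha>1$, and that for large $\alpha$ the extremal function may even have extraneous zeros. See also~\cite{HP} and the recent preprint~\cite{LXY}. Our first result shows that only the value of the constant is lost, provided the extremal function is replaced by a different one.

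\begin{theo}\label{theo:divisor}
Let $\om\in\DD$. There is a constant $C=C(\om)$ with the following property. If $0<p<\infty$ and $Z$ is the zero sequence of a nontrivial function in $A^p_\om$, then there is a function $G$ with zero sequence $Z$ and $\|G\|_{A^p_\om}=1$ such that
\begin{equation}\label{eq:div}
\|f/G\|_{A^p_\om}^p\le C\|f\|_{A^p_\om}^p
\end{equation}
for all $f\in A^p_\om$ vanishing on $Z$, and
\begin{equation}\label{eq:mult}
\|qG\|_{A^p_\om}^p\le C\|q\|_{H^p}^p,\quad q\in H^p.
\end{equation}
\end{theo}

We next consider generators. Invariant subspaces of $A^2$ can have any index~\cite{ABFP}, whereas $[f]$ always has index one. The most one can ask of a Beurling theorem with a single generator is therefore that it covers all subspaces of index one. Aleman, Richter and Sundberg~\cite{ARS} proved this for $A^2$, as a part of their wandering subspace theorem, and Shimorin~\cite{Sh2,Sh3} proved it for $A^2_\alpha$ with $-1<\alpha\le1$. For other exponents the result of~\cite{ARS} assumes that a generator is already available; see also~\cite[Chapter~3]{HKZ}.

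\begin{lettertheorem}\label{theo:ARS}
Let $1<p<\infty$, let $M$ be a singly generated invariant subspace of $A^p$, and let $\phi$ be its extremal function. Then $M=[\phi]$, and $\|f/\phi\|_{A^p}\le\|f\|_{A^p}$ for all $f\in M$.
\end{lettertheorem}

As far as we know, it has remained open whether a subspace of index one must be singly generated, both in $A^p$ with $p\ne2$ and in $A^2_\alpha$ with $\alpha>1$. In the latter case the extremal function cannot serve as a generator in general. Our main result answers the question for all exponents and all doubling weights.

\begin{theo}\label{theo:main}
Let $0<p<\infty$ and $\om\in\DD$, and let $M$ be an invariant subspace of $A^p_\om$. Then the following conditions are equivalent:
\begin{itemize}
\item[\rm(a)] $M$ has index one;
\item[\rm(b)] $M$ is singly generated;
\item[\rm(c)] $M=[G]$ for a function $G$ of unit norm which satisfies \eqref{eq:div} for all $f\in M$, and \eqref{eq:mult}, with $C=C(\om)$.
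\end{itemize}
\end{theo}

The function $G$ plays the role of an inner function. Indeed, we obtain the following extension to $\DD$ of the factorization established in~\cite{ARS} for $A^p$.

\begin{coro}\label{coro:fact}
Let $0<p<\infty$ and $\om\in\DD$. Every nontrivial $f\in A^p_\om$ can be written as $f=GF$, where $F$ is cyclic in $A^p_\om$, $\|F\|^p_{A^p_\om}\le C\|f\|^p_{A^p_\om}$, $[G]=[f]$, and
$$
C^{-1}\|q\|_{A^p_\om}^p\le\|qG\|_{A^p_\om}^p\le C\|q\|_{H^p}^p,\quad q\in H^p.
$$
Here $C=C(\om)$.
\end{coro}

To see this, apply Theorem~\ref{theo:main} to $M=[f]$ and put $F=f/G$. There are polynomials $q_n$ with $q_nf\to G$, and \eqref{eq:div} gives $q_nF\to1$. Since the polynomials are dense in $A^p_\om$, the function $F$ is cyclic. Further, $qG\in M$ for $q\in H^p$ by \eqref{eq:mult} and polynomial approximation, so \eqref{eq:div} applies to $qG$.

Theorems~\ref{theo:main} and~\ref{theo:ARS} together yield an exact statement in the unweighted case.

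\begin{coro}\label{coro:Ap}
Let $1<p<\infty$. Every invariant subspace of $A^p$ of index one is generated by its extremal function, and this function divides the subspace contractively.
\end{coro}

The idea behind the proofs comes from~\cite{KR} and, ultimately, from~\cite{L}. There the logarithmic potential of a zero sequence $Z$ is exchanged, at a bounded cost in norm, for the \emph{nonnegative} function
$$
k_Z(z)=\frac{|z|^2}2\sum_{a\in Z}\frac{(1-|a|^2)^2}{|1-\overline az|^2}.
$$
We make this exchange for continuous measures. The weight determines a measure $\nu$, and a curvature equation attached to $M$ splits it as $\nu=\eta+\beta$. Removing the mass $\eta$ from the solution produces the analytic function $G$. The factor $e^{-k_\eta}$ gained in this way gives \eqref{eq:mult}, and the complementary factor $e^{-k_\beta}$ gives \eqref{eq:div}. No biharmonic Green function and no Hilbert space geometry is needed.

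The use of a curvature equation in this context is due to Kraus~\cite{K}, who identified the zero sequences of $A^2_1$ with the critical sets of Blaschke products. Ivrii~\cite{I} attached a canonical solution of the Gauss curvature equation to each singly generated invariant subspace of $A^2_1$, and used it to find a generator which is the derivative of a bounded function. Our Proposition~\ref{prop:pde} is modelled on these works, but takes its boundary values from the point evaluations on $M$, so that no generator is required beforehand. To prove that $G$ belongs to $M$ and generates it, we use a localization of the Cauchy integral in the manner of Vitushkin~\cite{V}.

We leave two questions open. We do not know whether a subspace of finite index $n\ge2$ in $A^p_\om$ is always generated by $n$ functions, nor whether Theorem~\ref{theo:divisor} survives for rapidly decreasing weights.

Section~\ref{sec:aux} contains two auxiliary results. Theorem~\ref{theo:divisor} is proved in Section~\ref{sec:div}, and Theorem~\ref{theo:main} in Section~\ref{sec:index}. We write $a\lesssim b$ if $a\le Cb$, and $a\asymp b$ if $a\lesssim b\lesssim a$.

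\section{Luecking's function and regularization of the weight}\label{sec:aux}

Let $D_r=\{|z|<r\}$, $\vp_a(z)=\frac{a-z}{1-\overline az}$ and $B(a,s)=\{z:|\vp_a(z)|<s\}$. The Green function of $\D$ is $g(z,\z)=-\log|\vp_\z(z)|$. The symbol $\Delta$ stands for the distributional Laplacian divided by $2\pi$, so that $\Delta\log|z-a|=\delta_a$. The measure
$$
d\lambda(z)=\frac{2\,dA(z)}{(1-|z|^2)^2}=\Delta\log\frac1{1-|z|^2}
$$
is M\"obius invariant. For a measure $\mu$ with $0\le\mu\le A\lambda$ we set
\begin{align*}
k_\mu(z)&=\frac{|z|^2}2\int_\D\frac{(1-|\z|^2)^2}{|1-\overline\z z|^2}\,d\mu(\z),\\
d_\mu(z)&=\int_\D\left(g(z,\z)-\frac{1-|\vp_\z(z)|^2}2\right)d\mu(\z),
\end{align*}
and $d\mu^*(z)=e^{-k_\mu(z)}(1-|z|^2)\,d\mu(z)$. Further, $k_\mu^a=k_{\mu_a}\circ\vp_a$, where $\mu_a$ is the image of $\mu$ under $\vp_a$. Part (i) of the next lemma is the continuous form of the computation used in~\cite{L,KR}. The other parts rest on the observation that $\mu^*$ has bounded balayage.

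\begin{lem}\label{lem:k}
Let $0\le\mu\le A\lambda$. The following statements hold with constants depending only on $A$:
\begin{itemize}
\item[\rm(i)] $0\le d_\mu\lesssim1$, $(1-|z|)|\nabla k_\mu(z)|\lesssim1$ and $\Delta(k_\mu-d_\mu)=\mu$;
\item[\rm(ii)] $\int_\D|q|^p\,d\mu^*\lesssim\|q\|_{H^p}^p$ for $0<p<\infty$ and $q\in H^p$;
\item[\rm(iii)] $\int_\D g(z,\z)\,d\mu^*(z)\lesssim1-|\z|^2$ for $\z\in\D$;
\item[\rm(iv)] for $a\in\D$ we have $k^a_\mu\ge0$, $k_\mu^a(a)=0$, $\Delta(k^a_\mu-d_\mu)=\mu$,
$$
\int_\D e^{-k_\mu^a}(1-|\vp_a|^2)\,d\mu\lesssim1\quad\text{and}\quad\sup_\D|k^a_\mu-k_\mu|\lesssim\frac1{(1-|a|)^2}.
$$
\end{itemize}
\end{lem}

\begin{proof}
The function $\log\frac1s-\frac12(1-s^2)$ is nonnegative on $(0,1)$ and is $O((1-s)^2)$ as $s\to1$. The bounds for $d_\mu$ therefore follow from the invariance of $\lambda$. Differentiation gives $|\nabla k_\mu(z)|\lesssim\int_\D|1-\overline\z z|^{-3}\,dA(\z)\lesssim(1-|z|)^{-1}$. Moreover,
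$$
\frac{|z|^2}2\frac{(1-|\z|^2)^2}{|1-\overline\z z|^2}+\frac{1-|\vp_\z(z)|^2}2=\frac{1-|\z|^2}2\operatorname{Re}\frac{1+\overline\z z}{1-\overline\z z}
$$
is harmonic in $z$. Hence the kernel of $k_\mu-d_\mu$ has Laplacian $\delta_\z$, and Fubini's theorem completes the proof of (i).

We next show that
\begin{equation}\label{eq:bal}
\int_\D\frac{1-|z|^2}{|\xi-z|^2}\,d\mu^*(z)\lesssim1,\quad\xi\in\T.
\end{equation}
The function
$$
N(s)=\int_{\{\z\in\D:|\xi-\z|\ge s\}}\frac{(1-|\z|^2)^2}{|\xi-\z|^2}\,d\mu(\z),\quad s>0,
$$
is finite, continuous and nonincreasing. If $|\xi-\z|\ge|\xi-z|$, then $|1-\overline\z z|\le2|\xi-\z|$. Thus $k_\mu(z)\ge N(|\xi-z|)/32$ for $|z|\ge\frac12$, and the part of the integral in \eqref{eq:bal} over this set is at most
$$
-\int_0^2e^{-N(s)/32}\,dN(s)\le32.
$$
The integral over $D_{1/2}$ is at most $4\mu(D_{1/2})$, and \eqref{eq:bal} follows.

Since $|q|^p$ is majorized by the Poisson integral of its boundary values, \eqref{eq:bal} implies (ii). For (iii), write $\z=|\z|\xi$ with $\xi\in\T$. Outside $B(\z,\frac12)$ we have
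$$
g(z,\z)\lesssim1-|\vp_\z(z)|^2\le4(1-|\z|^2)\frac{1-|z|^2}{|\xi-z|^2},
$$
and \eqref{eq:bal} applies. On $B(\z,\frac12)$ it suffices to use $\mu^*\lesssim(1-|\z|^2)\lambda$.

We have $\mu_a\le A\lambda$ and $d_{\mu_a}\circ\vp_a=d_\mu$. So all claims in (iv) but the last one follow from (i) and from (ii) with $q=1$, applied to $\mu_a$. Finally, a direct computation gives
$$
k_\mu(z)-k^a_\mu(z)=\frac12\int_\D\frac{(1-|\z|^2)^2}{|1-\overline\z z|^2}\cdot\frac{|z-az\overline\z|^2-|z-a|^2}{|1-\overline a\z|^2}\,d\mu(\z).
$$
The last numerator has modulus at most $4|1-\overline\z z|$, and $\int_\D|1-\overline\z z|^{-1}\,dA(\z)$ is bounded in $z$.
\end{proof}

The second lemma replaces $\om$ by a weight of the form appearing in Lemma~\ref{lem:k}. For $A^p_\alpha$ one may simply take $L(z)=-(1+\alpha)\log(1-|z|^2)$.

\begin{lem}\label{lem:L}
Let $\om\in\DD$. There is a radial function $L\in C^2(\D)$ such that $\nu=\Delta L$ satisfies $0\le\nu\le A\lambda$ with $A=A(\om)$, and such that, with
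$$
d\sigma(z)=e^{-L(z)}(1-|z|^2)\,d\nu(z),
$$
the following statements hold with constants depending only on $\om$:
\begin{itemize}
\item[\rm(i)] $|L-k_\nu|\lesssim1$;
\item[\rm(ii)] $\int_\D|f|^p\,d\sigma\asymp\|f\|^p_{A^p_\om}$ for $0<p<\infty$ and $f\in\Hcal(\D)$;
\item[\rm(iii)] $(1-|z|^2)|f(z)|^p\lesssim e^{L(z)}\int_\D|f|^p\,d\sigma$ for $z\in\D$ and the same $p$ and $f$;
\item[\rm(iv)] the density of $\sigma$ is positive, and its values at any two points of a disc $B(a,\frac34)$ are comparable.
\end{itemize}
\end{lem}

\begin{proof}
Put $t=t(z)=-\log(1-|z|^2)$. Define $\ell(t)=-\log\widehat\om(|z|)$ for $t\ge0$, and $\ell(t)=\ell(0)$ for $t<0$. Then $\ell$ is continuous, nondecreasing and unbounded, and $\ell(t+1)-\ell(t)\lesssim1$ because $\om\in\DD$. Let $\Lambda=\ell*\rho$, where $\rho(s)=\frac14e^{-|s|/2}$. Since $\Lambda'=\rho*d\ell$ and $\Lambda''=\rho'*d\ell$, we have $\Lambda\in C^2$ and
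$$
|\Lambda-\ell|\lesssim1,\qquad0<\Lambda'\lesssim1,\qquad|\Lambda''|\le\tfrac12\Lambda'.
$$
Set $L(z)=\Lambda(t(z))$. Then
$$
d\nu=\left(\Lambda'(t)+|z|^2\Lambda''(t)\right)d\lambda\asymp\Lambda'(t)\,d\lambda.
$$
This gives $0\le\nu\le A\lambda$. It also gives (iv), because $\Lambda$ and $\log\Lambda'$ are Lipschitz functions. By Lemma~\ref{lem:k}(i), the function $L-k_\nu+d_\nu$ is harmonic and radial. It is thus equal to $L(0)+d_\nu(0)$, and (i) follows.

In polar coordinates $(1-|z|^2)\,d\lambda=2\,dt\,dm$, and so
$$
\sigma(\D\setminus D_r)\asymp\int_{t(r)}^\infty e^{-\Lambda}\Lambda'\,dt=e^{-L(r)}\asymp\widehat\om(r)\asymp\int_{\D\setminus D_r}\om\,dA.
$$
The means $\int_\T|f(r\xi)|^p\,dm(\xi)$ are nondecreasing in $r$, so this comparison of tails implies (ii). With $r=\frac{1+|z|}2$ it also implies
$$
(1-|z|)|f(z)|^p\le4\int_\T|f(r\xi)|^p\,dm(\xi)\le\frac4{\sigma(\D\setminus D_r)}\int_\D|f|^p\,d\sigma,
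$$
which yields (iii).
\end{proof}

From now on $L$, $\nu$ and $\sigma$ are fixed, and we work with the equivalent norm given by $\|f\|^p=\int_\D|f|^p\,d\sigma$. Subharmonicity and Lemma~\ref{lem:L}(iv) show that
\begin{equation}\label{eq:sub}
\sup_{B(a,1/2)}|f|^p\lesssim\frac1{\sigma(B(a,\frac34))}\int_{B(a,3/4)}|f|^p\,d\sigma,\quad a\in\D.
\end{equation}
If $f(a)=0$, then $|f/\vp_a|\le2|f|$ outside $B(a,\frac12)$, while $|f/\vp_a|\le2\sup_{B(a,1/2)}|f|$ inside this disc by the maximum principle. Hence \eqref{eq:sub} gives
\begin{equation}\label{eq:onezero}
\|f/\vp_a\|\le C(p,\om)\|f\|,\quad f(a)=0.
\end{equation}

\section{Zero divisors}\label{sec:div}

In this section $M$ is an invariant subspace of $A^p_\om$ of arbitrary index, and the implicit constants depend only on $\om$. Note that $qM\subset M$ for $q\in H^\infty$. Indeed, the dilations of $q$ are uniform limits of polynomials, and dominated convergence applies.

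Fix $\Pi\in\Hcal(\D)$ whose zeros are exactly the common zeros of $M$, multiplicities included, and write $\wt f=f/\Pi$. Define
$$
\kappa(a)=\kappa_M(a)=(1-|a|^2)\sup\left\{|\wt f(a)|^p:f\in M,\ \|f\|\le1\right\},\quad a\in\D.
$$
The functions $\wt f$ in this supremum form a locally bounded family without common zeros, so $\kappa$ is positive and continuous. By Lemma~\ref{lem:L}(iii) there is $c_0=c_0(\om)>0$ such that
\begin{equation}\label{eq:c0}
c_0|\Pi|^p\kappa\le e^L.
\end{equation}
For $f\in A^p_\om$ put
$$
\tau_f(a)=\int_\D\frac{1-|a|^2}{|1-\overline az|^2}|f(z)|^p\,d\sigma(z).
$$
By testing the definition of $\kappa(a)$ with $f(z)\big(\frac{1-|a|^2}{1-\overline az}\big)^{2/p}$ we find that
\begin{equation}\label{eq:ftau}
|\wt f|^p\le\kappa\,\tau_f,\quad f\in M.
\end{equation}
Dominated convergence gives
\begin{equation}\label{eq:taumean}
\int_\T\tau_f(r\xi)\,dm(\xi)=\int_\D\frac{1-r^2}{1-r^2|z|^2}|f(z)|^p\,d\sigma(z)\to0,\quad r\to1^-.
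\end{equation}

\begin{prop}\label{prop:pde}
There are radii $r_n\to1^-$ and functions $u_n\in C(\overline{D_{r_n}})$ and $u\in C(\D)$ with the following properties:
\begin{itemize}
\item[\rm(i)] $u_n=\log(c_0\kappa)$ on $\partial D_{r_n}$, and $\eta_n:=\Delta u_n=|\Pi|^pe^{u_n-L}\nu\le\nu$ in $D_{r_n}$;
\item[\rm(ii)] $u_n\to u$ locally uniformly, and $\eta:=\Delta u=|\Pi|^pe^{u-L}\nu\le\nu$ in $\D$;
\item[\rm(iii)] every $f\in M$ satisfies
$$
|\wt f(z)|^pe^{-u(z)}\le\int_\D\frac{g(z,\z)}{1-|\z|^2}|f(\z)|^p\,d\sigma(\z)\lesssim\tau_f(z),\quad z\in\D.
$$
\end{itemize}
\end{prop}

\begin{proof}
Fix $0<r<1$. Let $P_r$ and $V_r$ denote the Poisson integral and the Green potential in $D_r$, and let $h=P_r[\log(c_0\kappa)]$. The map
$$
v\mapsto h-V_r\left[|\Pi|^pe^{v-L}\nu\right]
$$
is continuous on the closed convex set $\{v\in C(\overline{D_r}):v\le h\}$. It takes this set into a compact subset of itself, because the measures in brackets have uniformly bounded densities on $D_r$. Schauder's theorem provides a fixed point $u_r$. It has the required boundary values, and $\eta_r:=\Delta u_r=|\Pi|^pe^{u_r-L}\nu$.

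The function $w=u_r+p\log|\Pi|-L$ is nonpositive on $\partial D_r$ by \eqref{eq:c0}, and $\Delta w\ge(e^w-1)\nu$. So $w$ is subharmonic in the open set $\{w>0\}$, which must be empty by the maximum principle. Thus $w\le0$ and $\eta_r\le\nu$.

Let $f\in M$ be nontrivial and put $\Phi_r=|\wt f|^pe^{-u_r}$. Since $\eta_r$ has bounded density, $u_r\in C^1\cap W^{2,2}_{\rm loc}$ in $D_r$. Away from the finitely many zeros of $\wt f$ the chain rule gives
$$
\Delta\Phi_r\ge\Phi_r\Delta\log\Phi_r=-\Phi_r\eta_r=-|f|^pe^{-L}\nu.
$$
Hence the continuous function $\Phi_r-V_r[|f|^pe^{-L}\nu]$ is subharmonic outside a finite set, and therefore in all of $D_r$. Its boundary values are at most $\tau_f/c_0$ by \eqref{eq:ftau}. As the Green function of $D_r$ is at most $g$, we obtain
\begin{equation}\label{eq:Phir}
\Phi_r(z)\le\frac{r+|z|}{c_0(r-|z|)}\int_\T\tau_f(r\xi)\,dm(\xi)+\int_\D\frac{g(z,\z)}{1-|\z|^2}|f(\z)|^p\,d\sigma(\z).
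\end{equation}
The last integral is $\lesssim\tau_f(z)$. Outside $B(z,\frac12)$ this follows from $g(z,\z)\lesssim1-|\vp_z(\z)|^2$, and on $B(z,\frac12)$ it follows from \eqref{eq:sub} and Lemma~\ref{lem:L}(iv).

Now let $r\to1^-$. By \eqref{eq:taumean} and \eqref{eq:Phir}, the functions $u_r$ stay bounded below at any point where $\wt f\ne0$. They are subharmonic and at most $L-p\log|\Pi|$. The maximum principle, applied on circles free of zeros of $\Pi$, shows that they are locally uniformly bounded above. On any fixed smaller disc, $u_r$ is a harmonic function minus the Green potential of $\eta_r\le\nu$, and these potentials are uniformly bounded and equicontinuous. By Harnack's theorem and a diagonal argument, some sequence $u_n=u_{r_n}$ converges locally uniformly. Passing to the limit in the equation and in \eqref{eq:Phir} gives (ii) and (iii).
\end{proof}

By Lemma~\ref{lem:k}(i), the function $u+d_\eta-k_\eta$ is harmonic. Hence there is $G\in\Hcal(\D)$, with the same zeros as $\Pi$, such that
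\begin{equation}\label{eq:G}
|G|^p=|\Pi|^p\exp(u+d_\eta-k_\eta)\asymp|\Pi|^pe^{u-k_\eta}.
\end{equation}

\begin{prop}\label{prop:G}
The function $G$ satisfies $\|qG\|^p\lesssim\|q\|_{H^p}^p$ for all $q\in H^p$, and $\|f/G\|^p\lesssim\|f\|^p$ for all $f\in M$.
\end{prop}

\begin{proof}
By \eqref{eq:G} and the formula for $\eta$ we have $|G|^p\,d\sigma\asymp d\eta^*$. The first claim is thus Lemma~\ref{lem:k}(ii).

Put $\beta=\nu-\eta$, so that $0\le\beta\le A\lambda$. By Lemma~\ref{lem:L}(i), $L-k_\eta=k_\beta+O(1)$. For $f\in M$ and $\Phi=|\wt f|^pe^{-u}$ we therefore get
\begin{align*}
\|f/G\|^p&\asymp\int_\D\Phi\,e^{-k_\beta}(1-|z|^2)\,d\nu\\
&\le\int_\D\Phi\,(1-|z|^2)\,d\eta+\int_\D\Phi\,d\beta^*.
\end{align*}
The first integral on the last line equals $\|f\|^p$. For the second one, Proposition~\ref{prop:pde}(iii), Fubini's theorem and Lemma~\ref{lem:k}(iii) give
$$
\int_\D\Phi\,d\beta^*\le\int_\D\left(\int_\D g(z,\z)\,d\beta^*(z)\right)\frac{|f(\z)|^p}{1-|\z|^2}\,d\sigma(\z)\lesssim\|f\|^p,
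$$
and the second claim follows.
\end{proof}

\begin{proofof}{Theorem~\ref{theo:divisor}}
Let $M$ consist of the functions in $A^p_\om$ that vanish on $Z$. Its common zeros are exactly the points of $Z$, so $G$ has zero sequence $Z$. Proposition~\ref{prop:G} with $q=1$ gives $\|G\|^p\lesssim1$, and hence $G\in M$. The same proposition with $f=G$ gives $\|G\|^p\gtrsim1$. It remains to normalize $G$ and to use Lemma~\ref{lem:L}(ii).
\end{proofof}

\section{Invariant subspaces of index one}\label{sec:index}

We keep the notation of Section~\ref{sec:div}, but the implicit constants may now depend on $p$ as well. For $a\in\D$, the subspace $M_a=\{f\in M:\wt f(a)=0\}$ has codimension one in $M$ and contains $(z-a)M$. Thus $M$ has index one if and only if $M_0=zM$. For each $a$ we choose $f_a\in M$ with
$$
\|f_a\|=1,\qquad(1-|a|^2)|\wt f_a(a)|^p\ge\kappa(a)/2.
$$
The first assertion of the following lemma is a well-known division property, see~\cite{R}. We need the uniform estimate which comes out of its proof.

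\begin{lem}\label{lem:local}
Let $M$ have index one. Then $M_a=(z-a)M$ for all $a\in\D$. Moreover, there is $s_0=s_0(p,\om)\in(0,\frac14)$ such that
\begin{equation}\label{eq:local}
\kappa(b)\lesssim(1-|a|)|\wt f_a(b)|^p,\quad a\in\D,\ b\in B(a,s_0).
\end{equation}
\end{lem}

\begin{proof}
Suppose that $M_a=(z-a)M=\vp_aM$ for some $a$. For $f\in M$ put
$$
c(f)=\frac{\wt f(a)}{\wt f_a(a)},\qquad Sf=\frac{f-c(f)f_a}{\vp_a}\in M.
$$
Then $|c(f)|^p\le2\|f\|^p$, and $\|Sf\|\le C(p,\om)\|f\|$ by \eqref{eq:onezero}. Since $\|\cdot\|^{\min\{p,1\}}$ is subadditive, there is $s_0=s_0(p,\om)$ such that, for $|w|<s_0$, the series $h=\sum_{j\ge0}w^jS^jf$ converges in $M$ and $\|h\|\lesssim\|f\|$. We have
$$
f=h-wSh=c(h)f_a+(\vp_a-w)Sh.
$$
Take $w=\vp_a(b)$ with $b\in B(a,s_0)$. Dividing by $\Pi$ and evaluating at $b$ gives $\wt f(b)=c(h)\wt f_a(b)$. This proves \eqref{eq:local} for the given $a$, and in particular $\wt f_a(b)\ne0$. If $f\in M_b$, it follows that $c(h)=0$, and so $f\in(\vp_a-w)M=(z-b)M$.

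The property $M_a=(z-a)M$ thus spreads from $a$ to $B(a,s_0)$. It holds at the origin, and hence everywhere.
\end{proof}

We call a positive function $\tau$ on $\D$ \emph{$R$-regular} if $\tau(z)\le R\tau(\z)$ whenever $|\vp_z(\z)|<\frac12$. The functions $|1-\overline az|^{-2}$ and $\tau_f$, $f\not\equiv0$, are $R$-regular with an absolute constant $R$. By Lemma~\ref{lem:k}(i), $e^{-k_\eta}$ is $R$-regular with $R=R(\om)$. The next result turns a function analytic in a smaller disc into an element of $M$.

\begin{prop}\label{prop:approx}
Let $M$ have index one, let $\frac12\le r<1$, and let $\tau$ be $R$-regular. Let $F$ be a bounded analytic function in $D_r$ whose boundary values satisfy $|F|^p\le\kappa\tau$ almost everywhere on $\partial D_r$, and put $J=\int_\T\tau(r\xi)\,dm(\xi)$. Then there is $T\in M$ such that
\begin{equation}\label{eq:approx1}
\int_\D|T-\Pi F\chi_{D_r}|^p\,d\sigma\le C(p,\om,R)\,J
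\end{equation}
and
\begin{equation}\label{eq:approx2}
|\wt T(a)-F(a)|\le C_a(1-r)^2J^{1/p},\quad|a|\le2r-1,
\end{equation}
where $C_a$ depends only on $a$, $\kappa(a)$, $p$, $\om$ and $R$.
\end{prop}

\begin{proof}
Divide $\partial D_r$ into arcs $I_1,\dots,I_N$ of equal length, with midpoints $a_j$, so that $N\asymp(1-r)^{-1}$ and the closure of $I_j$ lies in $B(a_j,s_0)$. Put
$$
K_j(z)=\left(\frac{1-r^2}{1-\overline{a_j}z}\right)^2,\qquad h_j=K_jf_{a_j}\in M,\qquad c_j^p=(1-r)\tau(a_j).
$$
We have $|K_j|\asymp1$ on $I_j$. By \eqref{eq:local}, the function $\wt h_j$ has no zeros on the closure of $I_j$, and $|F/\wt h_j|\lesssim c_j$ on $I_j$. Moreover,
\begin{equation}\label{eq:sums}
\sum_jc_j^p\lesssim J,\qquad\sum_j|K_j(z)|\lesssim\int_\T\frac{1-r}{|1-r\overline\xi z|^2}\,dm(\xi)\le1.
\end{equation}
For $z\in\D\setminus\partial D_r$ define
$$
E(z)=\sum_j\frac{h_j(z)}{2\pi i}\int_{I_j}\frac{F(\z)}{\wt h_j(\z)}\frac{d\z}{\z-z},\qquad T=\Pi F\chi_{D_r}-E.
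$$

We first show that $T$ extends to an element of $M$. By Lemma~\ref{lem:local} we can divide finitely many zeros out of a nontrivial element of $M$, and obtain $h_0\in M$ such that $\wt h_0$ has no zeros in $\overline{D_r}$. Cauchy's formula gives
$$
\Pi(z)F(z)\chi_{D_r}(z)=\frac{h_0(z)}{2\pi i}\int_{\partial D_r}\frac{F(\z)}{\wt h_0(\z)}\frac{d\z}{\z-z},\quad|z|\ne r.
$$
Therefore
$$
T(z)=\sum_j\frac1{2\pi i}\int_{I_j}F(\z)Q_{j,\z}(z)\,d\z,\qquad Q_{j,\z}(z)=\frac1{\z-z}\left(\frac{h_0(z)}{\wt h_0(\z)}-\frac{h_j(z)}{\wt h_j(\z)}\right).
$$
The function in parentheses belongs to $M_\z$, so $Q_{j,\z}\in M$ by Lemma~\ref{lem:local}. For fixed $z$, $Q_{j,\z}(z)$ is continuous in $\z$ on the closure of $I_j$. It is bounded by a constant multiple of $1+|h_0(z)|+|h_j(z)|$, uniformly in $z$ and $\z$. This is clear for $|z|\ge\frac{1+r}2$, and follows from the maximum principle for the other $z$. If $Q_{j,\z}$ is replaced by step functions of $\z$ on finer and finer partitions of $I_j$, the integrals become elements of $M$. These converge in norm by dominated convergence, and hence $T\in M$.

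To estimate $E$, let $\ell_j(z)=\int_{I_j}|\z-z|^{-1}|d\z|$. Then $|E|\lesssim\sum_jc_j|f_{a_j}||K_j|\ell_j$, and consequently
$$
|E|^p\lesssim\sum_jc_j^p|f_{a_j}|^p\ell_j^p.
$$
For $p\le1$ this follows from subadditivity, and for $p>1$ from H\"older's inequality and the second estimate in \eqref{eq:sums}. Outside $B(a_j,\frac12)$ we have $\ell_j\lesssim1$. Inside this disc,
$$
\ell_j(z)\lesssim\log\left(2+\frac{1-r}{\big||z|-r\big|}\right),
$$
so the area mean of $\ell_j^p$ over the disc is bounded. Thus $\int_\D|f_{a_j}|^p\ell_j^p\,d\sigma\lesssim1$ by \eqref{eq:sub} and Lemma~\ref{lem:L}(iv), and \eqref{eq:approx1} follows from \eqref{eq:sums}.

Finally, let $|a|\le2r-1$. With constants depending on $a$ and $\kappa(a)$, we have $|\wt f_{a_j}(a)|\lesssim1$, $|K_j(a)|\lesssim(1-r)^2$ and $\ell_j(a)\lesssim1-r$. Hence
$$
|(E/\Pi)(a)|\lesssim(1-r)^3N\max_jc_j\lesssim(1-r)^2J^{1/p},
$$
which is \eqref{eq:approx2}.
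\end{proof}

Letting $r\to1^-$ in \eqref{eq:approx1} gives a criterion for membership.

\begin{coro}\label{coro:member}
Let $M$ have index one, and let $f\in A^p_\om$ be such that $f/\Pi$ is analytic. Suppose that $|f/\Pi|^p\le\kappa_M\tau$ in $\D$, where $\tau$ is $R$-regular for some $R$ and $\int_\T\tau(r\xi)\,dm(\xi)\to0$ as $r\to1^-$. Then $f\in M$.
\end{coro}

\begin{proofof}{Theorem~\ref{theo:main}}
Clearly (c) implies (b). If $M=[f]$, then $zM$ is closed by \eqref{eq:onezero}. So $\C f+zM$ is closed too, and it contains all polynomial multiples of $f$. Thus $M=\C f+zM$. Since $zM\subset M_0\ne M$, (b) implies (a).

Assume (a), and let $G$ be defined by \eqref{eq:G}. We will prove that $M=[G]$. Then (c) follows from Proposition~\ref{prop:G}, after normalizing $G$ as in the proof of Theorem~\ref{theo:divisor}.

We need versions of $G$ centered at other points. Let $(\Omega,v,\mu)$ be either $(D_{r_n},u_n,\eta_n)$, with $\eta_n$ extended by zero to $\D$, or $(\D,u,\eta)$. For $a\in\Omega$, Lemma~\ref{lem:k}(iv) shows that there is a zero-free analytic function $F^a$ in $\Omega$ with
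$$
|F^a(z)|^p=\frac{(1-|a|^2)^2}{|1-\overline az|^2}\exp\left(v(z)+d_\mu(z)-k_\mu^a(z)\right).
$$
By the same lemma and the identity $\mu=|\Pi|^pe^{v-L}\nu$ in $\Omega$,
\begin{equation}\label{eq:Fa}
\begin{split}
|F^a(a)|^p&\ge e^{v(a)},\\
\int_\Omega|\Pi F^a|^p\,d\sigma&\lesssim(1-|a|^2)\int_\D e^{-k^a_\mu}(1-|\vp_a|^2)\,d\mu\lesssim1-|a|^2.
\end{split}
\end{equation}

\medskip\noindent\emph{Step 1: $e^u\lesssim\kappa$.} Fix $a\in\D$ and take $\Omega=D_{r_n}$ with $n$ large. By Proposition~\ref{prop:pde}(i), the function $F^a$ satisfies the hypothesis of Proposition~\ref{prop:approx} with
$$
\tau(z)=C\frac{(1-|a|^2)^2}{|1-\overline az|^2},\qquad J\lesssim1-|a|^2.
$$
By \eqref{eq:approx1} and \eqref{eq:Fa}, the resulting function $T_n\in M$ satisfies $\|T_n\|^p\lesssim1-|a|^2$. Hence $|\wt T_n(a)|^p\lesssim\kappa(a)$, with a constant independent of $a$ and $n$. On the other hand, \eqref{eq:approx2} and \eqref{eq:Fa} give $\liminf_{n\to\infty}|\wt T_n(a)|^p\ge e^{u(a)}$. This proves the claim.

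\medskip\noindent\emph{Step 2: $k_\eta(r\xi)\to\infty$ as $r\to1^-$ for almost every $\xi\in\T$.} Fix a nontrivial $f\in M$. We first note that $\tau_f$ has nontangential limit zero almost everywhere. For each $\rho<1$, the part of $\tau_f$ coming from $D_\rho$ tends to zero uniformly at $\T$. The remaining part is at most four times the Poisson integral of the radial projection of $|f|^p\chi_{\D\setminus D_\rho}\sigma$ to $\T$. The mass of this measure tends to zero as $\rho\to1^-$, so the weak type inequality for the nontangential maximal function gives the assertion.

Let $X$ be the set of $\xi\in\T$ with $\liminf_{r\to1^-}k_\eta(r\xi)<\infty$. For $\xi\in X$, Fatou's lemma gives
$$
\int_\D\frac{(1-|\z|^2)^2}{|1-\overline\z\xi|^2}\,d\eta(\z)<\infty.
$$
If $z$ stays in a Stolz angle at $\xi$, then $|1-\overline\z\xi|\lesssim|1-\overline\z z|$ for all $\z\in\D$. So $k_\eta$ is bounded in each such angle. By \eqref{eq:G} and Proposition~\ref{prop:pde}(iii),
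$$
|f/G|^p\lesssim\tau_f\,e^{k_\eta}.
$$
Thus the analytic function $f/G\not\equiv0$ has nontangential limit zero almost everywhere on $X$. By the Luzin--Privalov uniqueness theorem~\cite[Chapter~XIV]{Z}, such a function cannot have nontangential limit zero on a set of positive measure. Hence $m(X)=0$.

\medskip\noindent\emph{Step 3: $G\in M$.} By \eqref{eq:G} and Step~1 we have $|G/\Pi|^p\lesssim\kappa e^{-k_\eta}$. By Step~2 and bounded convergence, $\int_\T e^{-k_\eta(r\xi)}\,dm(\xi)\to0$. Since $G\in A^p_\om$ by Proposition~\ref{prop:G}, Corollary~\ref{coro:member} shows that $G\in M$.

\medskip\noindent\emph{Step 4: $M\subset[G]$.} The subspace $M'=[G]$ has index one, because (b) implies (a). Its common zeros are those of $\Pi$, so we may define $\kappa_{M'}$ with the same $\Pi$. Take $\Omega=\D$. For each $a\in\D$,
$$
\left|\frac{\Pi F^a}G\right|^p=\frac{(1-|a|^2)^2}{|1-\overline az|^2}\,e^{k_\eta-k_\eta^a}
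$$
is bounded in $\D$ by Lemma~\ref{lem:k}(iv). Therefore $\Pi F^a\in M'$, and \eqref{eq:Fa} gives
$$
\kappa_{M'}(a)\ge(1-|a|^2)\frac{|F^a(a)|^p}{\|\Pi F^a\|^p}\gtrsim e^{u(a)},
$$
with a constant independent of $a$. If $f\in M$ is nontrivial, Proposition~\ref{prop:pde}(iii) now yields
$$
|f/\Pi|^p\lesssim e^u\tau_f\lesssim\kappa_{M'}\tau_f.
$$
In view of \eqref{eq:taumean}, Corollary~\ref{coro:member} applied to $M'$ shows that $f\in M'$. Together with Step~3 this gives $M=[G]$.
\end{proofof}

\end{document}
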